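\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MA}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[The Minkowski problem on a hemisphere]{The Minkowski problem on a hemisphere and translators of Gauss curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete, noncompact convex hypersurfaces in $\R^{n+1}$ whose Gauss curvature is a given function on the open hemisphere, provided this function vanishes at the equator like the $q$-th power of the distance, with $2<q<3$. Every solution projects onto a cylinder $L\times\R^m$ with bounded convex cross-section, and every such cylinder carries exactly one solution up to translation. This yields, in all dimensions, the classification of translators of the flow by $K^\alpha$ for $\frac13<\alpha<\frac12$, and a Bernstein theorem: the only entire translator is the rotationally symmetric one. The exponent $\frac13$ is optimal.
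\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete, noncompact, strictly convex hypersurface in $\R^{n+1}$, $n\geq2$. After a rotation, its Gauss curvature $K$ can be viewed as a function on an open convex subset $D$ of the hemisphere $\mathbb{S}^n_-=\{X\in\mathbb{S}^n: X_{n+1}<0\}$. The noncompact Minkowski problem asks which functions arise in this way, and to what extent they determine $M$. It was studied by Pogorelov \cite{P} and Chou--Wang \cite{CW95}, and was extended by Huang--Liu \cite{HL} to the $p$-curvature $KH^{p-1}$, where $H$ is the support function.

If $D$ is strictly contained in a hemisphere, one prescribes $H$ on $\partial D$, and uniqueness follows from the comparison principle. Here we treat the case $D=\mathbb{S}^n_-$, called type II in \cite{HL}. The function $u(x)=H(x,-1)$ is then an entire convex solution of
\begin{equation}\label{MA}
\det D^2u=f\quad\text{in }\R^n,\qquad f(x)=(1+|x|^2)^{-\frac{n+2}2}\,K\Big(\frac{(x,-1)}{\sqrt{1+|x|^2}}\Big)^{-1},
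\end{equation}
and it is not clear beforehand what should take the place of boundary values.

By a \emph{solution} we mean the boundary $M$ of the closed epigraph of a $C^2$ convex function $v$, defined on an open convex set $\Omega^*\subset\R^n$, whose graph has spherical image $\mathbb{S}^n_-$ and Gauss curvature $K$. We call $\Omega^*$ the \emph{domain} of $M$, and say that $M$ is \emph{entire} if $\Omega^*=\R^n$. This class contains all complete, strictly convex hypersurfaces of type II with curvature $K$. As in \cite{U98,CCK}, it also allows $M$ to have vertical pieces over $\partial\Omega^*$; such pieces do occur \cite{CDL}.

The volume of $\Omega^*$ equals $\int f$. When this is finite, $\Omega^*$ is bounded, and each convex domain of that volume carries exactly one solution up to translation; see Urbas \cite{U88,U98} and McCann \cite{Mc}. When it is infinite, there are existence theorems of Chou--Wang \cite{CW96} and Jian--Wang \cite{JW}, and of Huang--Liu \cite{HL} for $p>n+1$. Classifications are known in special situations. These include $f\equiv1$, which is the J\"orgens--Calabi--Pogorelov theorem, its perturbations \cite{CL}, and the case $n=2$, $K=|X_3|^q$, $q>4$, settled by Choi--Choi--Kim \cite{CCK}.

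We assume throughout that $K$ is positive and locally H\"older continuous on $\mathbb{S}^n_-$, and that
\begin{equation}\label{Kq}
K(X)/|X_{n+1}|^{q}\to1\quad\text{as }X_{n+1}\to0 .
\end{equation}
Neither symmetry nor a rate of convergence is required. The integral of $f$ is infinite exactly when $q\geq2$. For $1\leq m\leq n$, an \emph{$m$-cylinder} is a subset of $\R^n$ which in some orthonormal coordinates $x=(x',x'')$ has the form $L\times\R^m$, where $L\subset\R^{n-m}$ is nonempty, bounded, open and convex. The only $n$-cylinder is $\R^n$.

\textbf{When $2<q<3$}, we find all solutions.

\begin{theorem}\label{T1}
Let $K$ satisfy \eqref{Kq} with $2<q<3$. Then the domain of every solution is an $m$-cylinder for some $1\leq m\leq n$. Conversely, every such cylinder is the domain of a solution, which is unique up to translation.
\end{theorem}

The main example is $K^\alpha=|X_{n+1}|$, that is, $q=1/\alpha$. It describes the \emph{translators} of the flow by the $\alpha$-th power of the Gauss curvature. They are given by the smooth convex functions $v$, on open convex sets $\Omega^*$, with
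\begin{equation}\label{trans}
\det D^2v=(1+|Dv|^2)^{\frac{n+2}2-\frac1{2\alpha}}\ \text{ in }\Omega^*,\qquad |Dv|\to\infty\ \text{ at }\partial\Omega^*.
\end{equation}
One may think of them as the hypersurfaces of constant $p$-curvature, $p=1-1/\alpha$, with the origin moved to infinity along the vertical axis.

\begin{theorem}\label{T2}
Let $\frac13<\alpha<\frac12$. The domains of translators are exactly the $m$-cylinders, $1\leq m\leq n$. A translator is determined by its domain up to translation, and a translate of it is invariant under the orthogonal group of the factor $\R^m$. In particular, every solution of \eqref{trans} on all of $\R^n$ is rotationally symmetric.
\end{theorem}

Jian and Wang \cite{JW} constructed infinitely many translators for each $\alpha\leq\frac12$ from entire solutions $u$ of \eqref{MA}, and proved that $\Omega^*=\R^n$ if $\alpha<\frac1{n+1}$. In the range of Theorem \ref{T2}, their nonsymmetric examples must therefore lie in slabs.

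\textbf{When $2<q<n+2$}, the same classification holds for those solutions whose horizontal sections are long in sufficiently many directions. Let $b_1(t)\geq\dots\geq b_n(t)$ be the semi-axes of the John ellipsoid of $\{v\leq t\}$. The \emph{rank} of $M$ is the largest $m$ with $\liminf_{t\to\infty}b_m(t)/b_1(t)>0$.

\begin{theorem}\label{T3}
Let $K$ satisfy \eqref{Kq}, and let $m$ be an integer with $0<q-2<m\leq n$. Then the domain of every solution of rank $m$ is an $m$-cylinder. Every $m$-cylinder $L\times\R^m$ is the domain of a solution of rank $m$, which is unique up to translation. It satisfies
\[
u(x)=h_L(x')+a|x''|^\gamma+o(|x'|+|x''|^\gamma)\quad\text{as }|x|\to\infty,\qquad \gamma=1+\frac{q-2}m,
\]
where $h_L$ is the support function of $L$, and $a>0$ depends only on $n,m,q$ and $|L|$.
\end{theorem}

Since the rank is at least one, Theorem \ref{T1} is a special case. Taking $m=n$ shows that for all $\frac1{n+2}<\alpha<\frac12$, a translator whose sections have bounded eccentricity is rotationally symmetric. This is a noncompact counterpart of the theorem of Brendle--Choi--Daskalopoulos \cite{BCD}. Taking $m=n-1$ shows that the exponent $\frac1{n+1}$ of Jian and Wang cannot be increased.

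\textbf{When $q\geq3$}, the domain no longer determines the solution.

\begin{theorem}\label{T4}
For every $\frac1{n+2}<\alpha\leq\frac13$ there is an entire translator which is not rotationally symmetric.
\end{theorem}

Thus the bounds $q<3$ and $\alpha>\frac13$ are optimal in every dimension. We do not treat the endpoint $q=2$, and we do not classify the solutions of rank $m\leq q-2$.

The proof has two main parts. The first is a slab theorem in the spirit of X.-J. Wang's theorem for the mean curvature flow \cite{W}. Blow-downs solve a transport problem in $\R^m$ with an unknown weight, which records the thickness of the sections. We show that the weight is constant by Aleksandrov reflection and Caffarelli's localisation argument \cite{C1}. The limit is then identified by the monotonicity formula of Collins--Tong \cite{CT} and by \cite{BCD}.

The second part is the uniqueness. The limiting Monge--Amp\`ere measure is carried by a subspace, so the usual Harnack inequality is not available for the difference of two solutions. We use instead that the convex envelope of $u^1+\Lambda(u^1-u^2)$ is a supersolution for every $\Lambda>0$, and that its contact set has almost full measure. Related uses of contact sets appear in Caffarelli \cite{C2} and Savin \cite{S}.

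Section 2 contains the reduction to \eqref{MA} and estimates for thin sections. Theorem \ref{T3} is proved in \S3: uniqueness in \S3.1 and \S3.2, the shape of the domain in \S3.3 and \S3.4, and existence in \S3.5. Theorem \ref{T4} is proved in \S4.

\section{Preliminaries}

\subsection{Support function}
Put $N=q-2\in(0,n)$ and $\mu=f\,dx$. Condition \eqref{Kq} gives
\begin{equation}\label{f}
f(x)|x|^{n-N}\to1\ \text{ as }|x|\to\infty,\qquad f(x)\leq C|x|^{N-n}\ \text{ for all }x .
\end{equation}
The letters $c,C$ denote positive constants, and $A\approx B$ means $cA\leq B\leq CA$. For a finite convex function $u$ on $\R^n$, let $v=u^*$ be its Legendre transform, which may take the value $+\infty$. The Monge--Amp\`ere measure of $u$ is
\[
\MA u(B)=|\partial u(B)|=|\{y:Dv(y)\in B\}|.
\]
We refer to \cite{G,R} for standard facts on convex functions.

If $M$ is a solution, the Legendre transform of its height function is $u=H(\cdot,-1)$, and it solves \eqref{MA}; see \cite[\S2]{HL}. Conversely, let $\MA u=\mu$ in $\R^n$. By \cite{C1}, a contact set $\partial v(y)$ with more than one point has no extreme point near which $f$ lies between positive constants. Such a set would therefore contain a line, which forces $\MA u=0$. So $u$ is strictly convex, and it is $C^2$ by \cite{C2}. Then $Du$ is a diffeomorphism onto the interior $\Omega^*$ of $\dom v$, and $v$ defines a solution. Translating $M$ amounts to adding an affine function to $u$.

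Nothing is assumed about the spherical image in \eqref{trans}. For Theorem \ref{T2} we therefore need the following lemma. In the comments after Theorem \ref{T3}, translators are understood to be of type II.

\begin{lemma}\label{onto}
If $\frac14<\alpha<\frac12$, every solution of \eqref{trans} satisfies $Dv(\Omega^*)=\R^n$.
\end{lemma}

\begin{proof}
By \cite[Theorem 26.5]{R}, $\Omega=Dv(\Omega^*)$ is open and convex, and $u=v^*$ has no subgradient outside $\Omega$. After adding an affine function, $u\geq c|x|+2$. Suppose $\Omega\neq\R^n$, and take an affine function $\ell$ with $|D\ell|=1$ and $\inf_\Omega\ell=0$. Choose $x_0\in\Omega$ with $\delta=\ell(x_0)$ small, and put $t=u(x_0)$.

The compact convex set $G=\{u+t\ell/\delta\leq3t\}$ lies in $\{0\leq\ell\leq3\delta\}\cap B_{Ct}$. Every interior point of the polar set $t(G-x_0)^\circ$ is a subgradient of $u+t\ell/\delta$ at a point of $G$, necessarily in $\Omega$. Hence $\mu(G)\geq ct/\delta$. But $N<2$ gives $\mu(G)\leq C\delta t$, which is impossible for small $\delta$.
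\end{proof}

\subsection{Horizontal sections}
For a finite convex function $u$ on $\R^n$, the sets
\[
S_t=\{y\in\R^n: v(y)\leq t\}
\]
are compact and convex. If $u_j\to u$ locally uniformly, then $\MA u_j\to\MA u$ weakly, and the sets $S_t$ converge in the Hausdorff metric for each $t>\min v$.

We call $u$ \emph{normalised} if $u\geq0=u(0)$. Then $v\geq0=v(0)$, and $S_t\subset S_{\lambda t}\subset\lambda S_t$ for $\lambda\geq1$. Put
\[
d(t)=\max_{S_t}|y|,\qquad r(t)=t/d(t).
\]
Outside $S_t$ we have $v(y)\geq r(t)|y|$, while $x\cdot y\geq\max\{u(x),v(y)\}$ for $y\in\partial u(x)$. Therefore
\begin{equation}\label{ball}
\partial u(B_{r(t)})\subset S_t,\qquad u\leq t\ \text{ in }B_{r(t)}.
\end{equation}

From now until the end of \S3, $m$ is an integer with $N<m\leq n$. The next two lemmas use only the inequality $\MA u\leq\mu$.

\begin{lemma}\label{grad}
Let $\MA u\leq\mu$. Let $S$ be a convex body on which $|v|\leq2t$, and which contains an $m$-dimensional disc of radius $d$. Let $P$ be the orthogonal projection onto the subspace parallel to this disc, and let $r=t/d$. Then $|S|\leq Cr^N$. If also $r^N\leq A|S|$, then for $0<\eta<1$ the sets
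\[
\{y\in S:|PDv|\leq\eta|Dv|\}\quad\text{and}\quad\{y\in S:|Dv|\geq r/\eta\}
\]
have measure at most $C\eta^c|S|$, where $C$ depends on $A$.
\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector parallel to the disc. The variation of $v$ on a chord of $S$ is at most $8t$, and the projection of $S$ onto $\xi^\perp$ has area at most $n|S|/(2d)$. So $\int_S|v_\xi|\leq Cr|S|$, and
\[
|\{y\in S:|PDv|>\Lambda r\}|\leq C|S|/\Lambda .
\]
Since $0<N<m$, integrating \eqref{f} first over the kernel of $P$ gives
\[
\mu\big(\{|Px|\leq \Lambda r,\ |Px|\leq\eta|x|\}\big)\leq C\eta^{m-N}(\Lambda r)^N,\qquad 0<\eta\leq1 .
\]
With $\eta=1$ and $\Lambda$ a large constant, we get $|S|\leq Cr^N$. With $\Lambda^{N+1}=\eta^{N-m}$ we get the bound for the first set. The second set is contained in $\{|PDv|\geq r/\sqrt\eta\}\cup\{|PDv|\leq\sqrt\eta\,|Dv|\}$.
\end{proof}

Fix an orthogonal splitting $\R^n=E\times F$ with $\dim F=m$. Write $x=(x',x'')$ and $\pi x=x''$, let $B''_d$ be the closed ball of radius $d$ in $F$, and put $L_t=S_t\cap E$. Statements about $E$ are void when $m=n$. The following lemma says that a thin section hardly grows in its thin directions.

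\begin{lemma}\label{fibre}
Let $m<n$, $\MA u\leq\mu$, $v\geq-t$ and $v(0)\leq t/2$. Suppose that
\[
B''_d\subset\pi S_t\subset B''_{Ad},\qquad (t/d)^N\leq A|S_t|,\qquad \diam L_t\leq\eps d .
\]
Then $L_{2t}$ is contained in a translate of $(1+C\eps^c)L_t$, where $C$ depends on $A$.
\end{lemma}

\begin{proof}
We have $S_{2t}\subset3S_t$. By John's lemma, $S_t$ contains an $m$-dimensional disc of radius $d/n$. Let $P$ be the corresponding projection.

Let $z$ be the centroid of $L_t$. Given $y\in S_t$, choose $\tilde y\in S_t$ with $\pi\tilde y=-\pi y/A$. Then $p=(y+A\tilde y)/(1+A)$ lies in $L_t$, and so does $z-(p-z)/n$. Hence $z=\theta y+(1-\theta)\hat y$ with $\hat y\in S_t$ and $\theta=\frac1{(1+A)(n+1)}$. It follows that
\begin{equation}\label{deep}
z+\theta\Delta\subset S_t,\qquad\text{where }\Delta=S_t-S_t .
\end{equation}

Let $\|\cdot\|$ be the gauge of $S_t-z$, and let $y_1\in L_{2t}$ maximise $\|y_1-z\|=:1+\delta$. Then $\delta\leq C$, and we may assume $\delta>0$. Take $y_2\in[z,y_1]$ with $\|y_2-z\|=1+\delta/2$. By \eqref{deep}, for small $c$ the set $Y=y_2+c\delta\Delta$ lies in $S_{2t}\setminus S_t$, and $c\delta\leq\theta/2$.

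Let $y=y_2+\zeta\in Y$ and $x=Dv(y)$. Since $v(y)>t$, we have $x\cdot y\geq x\cdot\bar y$ for all $\bar y\in S_t$, and in particular for $\bar y\in z+\zeta+\frac\theta2\Delta$. Thus
\[
cd\,|Px|\leq\tfrac\theta2h_\Delta(x)\leq x\cdot(y_2-z)\leq C\eps d\,|x| .
\]
Lemma \ref{grad}, applied to $S_{2t}$, gives $|Y|\leq C\eps^c|S_t|$. As $|Y|\geq c\delta^n|S_t|$, the lemma follows.
\end{proof}

We shall use the exponents
\[
\gamma=1+\frac Nm,\qquad\beta=1-\frac1\gamma=\frac N{m+N}.
\]

\begin{lemma}\label{iter}
Let $\MA u\leq\mu$ and $\dom v\subset\overline L\times F$, with $L\subset E$ bounded. Let $1\leq t\leq T$, $v\geq-t$ and $v(0)\leq t/2$. Suppose that for all $s\in[t,T]$,
\begin{equation}\label{good}
B''_{s^\beta/A}\subset\pi S_s\subset B''_{As^\beta},\qquad|L_s|\geq1/A .
\end{equation}
Then $|L_t|\geq(1-Ct^{-c})|L_T|$, where $C$ depends on $A$ and $\diam L$, but not on $T$.
\end{lemma}

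\begin{proof}
By \eqref{good} and convexity, $|S_s|\geq cs^{m\beta}=c(s/s^\beta)^N$. Apply Lemma \ref{fibre} at the levels $s=2^it\leq T$, with $\eps=Cs^{-\beta}$, and multiply.
\end{proof}

\section{The case of $q<m+2$}

Let $L\subset E$ be bounded, open and convex. Put
\[
c_*=\int_E(1+|x'|^2)^{\frac{N-n}2}dx',\qquad \bar\mu=c_*\,\delta_0(x')\otimes|x''|^{N-m}dx'',
\]
with $c_*=|L|=1$ if $m=n$. Our model is the function
\[
\bar u(x)=h_L(x')+w(x''),\qquad w(x'')=a|x''|^\gamma,\qquad |L|(\gamma-1)(a\gamma)^m=c_* .
\]
It satisfies $\MA\bar u=\bar\mu$, and it is invariant under the rescaling
\[
u_t(x)=t^{-1}u(tx',t^{1/\gamma}x'').
\]
The section of $u_t$ at level $s$ is the image of $S_{st}$ under $(y',y'')\mapsto(y',t^{-\beta}y'')$. If $\MA u=\mu$, then $\mu_t=\MA u_t$ does not depend on $u$. By \eqref{f} and dominated convergence, $\mu_t\to\bar\mu$ weakly as $t\to\infty$.

We shall use the following observation twice. Suppose that $\MA u$ is supported in $F$, that $L\times\{0\}\subset\dom v\subset\overline L\times F$, and that $\pi(\dom v)=F$. Then the interior of $\dom v$ is $L\times F$, and $D_{y'}v=0$ almost everywhere in it. Hence, for some convex function $U$ on $F$,
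\begin{equation}\label{split}
u=h_L(x')+U(x''),\qquad\MA u=|L|\,\delta_0\otimes\MA U .
\end{equation}

\subsection{Uniqueness}

\begin{proposition}\label{unique}
Let $0\in L$, and let $u^1,u^2$ solve \eqref{MA} with $u^i/\bar u\to1$ at infinity. Then $u^1-u^2$ is an affine function of $x''$. The same holds when $m=n$ and $f=|x|^{N-n}$, for Aleksandrov solutions which are $C^2$ away from the origin.
\end{proposition}

\begin{proof}
\emph{Step 1: rescaling.} Let $z=u^1-u^2$, $Q_t=\{\bar u\leq t\}$, and
\[
\Theta(t)=t^{-1}\min_\ell\,\sup_{Q_t}|z-\ell| ,
\]
where $\ell$ runs over the affine functions of $x''$. Let $\ell^t$ be a minimiser. Then $\Theta(t)\to0$. If the assertion fails, $\Theta(t)>0$ for large $t$. We can then choose $t_j\to\infty$ such that $\Theta(t)\leq2\Theta_j$ for all $t\geq t_j$, where $\Theta_j=\Theta(t_j)>0$.

For $s\geq t\geq t_j$ we have $|\ell^{2t}-\ell^t|\leq6\Theta_jt$ on $Q_t$, and hence $|\ell^{2t}-\ell^t|\leq C\Theta_jt(s/t)^{1/\gamma}$ on $Q_s$. Since $\gamma>1$, summing over dyadic $t$ gives $|z-\ell^{t_j}|\leq C_0\Theta_j(t_j+\bar u)$ in $\R^n$. Put
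\[
u^1_j=(u^1)_{t_j},\qquad u^2_j=(u^2+\ell^{t_j})_{t_j},\qquad z_j=(u_j^1-u_j^2)/\Theta_j,\qquad\mu_j=\mu_{t_j}.
\]
Then $|u^i_j-\bar u|\leq o(1)(1+\bar u)$ uniformly in $\R^n$, and
\begin{equation}\label{zj}
|z_j|\leq C_0(1+\bar u),\qquad\min_\ell\,\sup_{Q_1}|z_j-\ell|=1 .
\end{equation}
Define the relaxed limits
\[
\underline z(x)=\liminf_{j\to\infty,\ \xi\to x}z_j(\xi),\qquad\overline z(x)=\limsup_{j\to\infty,\ \xi\to x}z_j(\xi),
\]
and let $\underline b,\overline b$ be their restrictions to $F$. We may assume that the epigraphs of $z_j$ and of $-z_j$ converge, so that $\underline z$ and $\overline z$ do not change on passing to a further subsequence.

\emph{Step 2: supersolutions.} Fix $0<\eta<1/(4C_0)$, and set
\[
g^1_j=u^1_j+\eta z_j,\qquad g^2_j=u^2_j-\eta z_j .
\]
Let $\tilde g^i_j$ be the convex envelope of $g_j^i$ in $\R^n$, and let $\Gamma^i_j=\{\tilde g^i_j=g^i_j\}$. For large $j$,
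\begin{equation}\label{env}
\tfrac12\bar u-\tfrac12\leq\tilde g^i_j\leq\tfrac32\bar u+\tfrac12 .
\end{equation}
For fixed $j$ we have $g_j^i/\bar u\to1$ at infinity. So the interior of $\dom(g_j^i)^*$ is $L\times F$, and for $y$ in this set $g^i_j(x)-x\cdot y$ attains its minimum, at a point of $\Gamma_j^i$.

With $\Lambda=\eta/\Theta_j$ we have $(1+\Lambda)u_j^1=g_j^1+\Lambda u_j^2$. On $\Gamma_j^1$ the Hessian of $g^1_j$ is nonnegative, and $\det D^2u^1_j=\det D^2u^2_j$. The concavity of $\det^{1/n}$ therefore gives $\det D^2g_j^1\leq\det D^2u^1_j$ on $\Gamma_j^1$. The same applies to $g^2_j$. By the area formula,
\begin{equation}\label{super}
\MA\tilde g^i_j\leq\mu_j|_{\Gamma_j^i}.
\end{equation}
When $f=|x|^{N-n}$ the origin contributes nothing to \eqref{super}. Indeed, if $0\in\Gamma^1_j$, then $\partial\tilde g_j^1(0)+\Lambda\partial u_j^2(0)\subset(1+\Lambda)\partial u_j^1(0)$, which is a null set.

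\emph{Step 3: the limit inequalities.} Along a subsequence, $\tilde g^i_j\to\tilde g^i$ locally uniformly, and $\MA\tilde g^i\leq\bar\mu$. Undo the rescaling of $\tilde g_j^i$. By \eqref{env} and \eqref{super}, the resulting function satisfies the hypotheses of Lemma \ref{iter} with $t=t_j$, every $T$, and $A$ independent of $j$. So the convex set $\{(\tilde g^i_j)^*\leq1\}\cap E\subset\overline L$ has volume at least $(1-Ct_j^{-c})|L|$. Thus \eqref{split} applies to the limit, and
\[
\tilde g^1=h_L(x')+w_\eta(x''),\qquad \MA w_\eta\leq\MA w .
\]

Since $\tilde g_j^1\leq g_j^1$, we have
\begin{equation}\label{below}
w_\eta(x'')\leq w(x'')+\eta\,\underline z(x',x'')\quad\text{for all }x .
\end{equation}
By \eqref{super}, each point of the support of $\MA w_\eta$ is a limit of points of $\Gamma_j^1$. So $w_\eta=w+\eta\underline b$ on this support. The support contains $Dw_\eta^*(y)$ for almost every $y\in F$, and hence $w_\eta^*\leq(w+\eta\underline b)^*$. Together with \eqref{below}, this proves
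\begin{equation}\label{key}
w_\eta=\conv(w+\eta\underline b),\qquad\MA\big(\conv(w+\eta\underline b)\big)\leq\MA w
\end{equation}
for all small $\eta>0$. The same holds with $-\overline b$ in place of $\underline b$.

Outside any neighbourhood of the point of tangency, $w$ exceeds a tangent plane by at least $c(1+w)$, while $|\underline b|\leq C_0(1+w)$. This has two consequences.

First, given $x_0\in F$ and $\tau>0$, the tangent plane of $w$ at $x_0$, raised by $\eta(\underline b(x_0)-\tau)$, lies below $w+\eta\underline b$ for small $\eta$. Therefore $(w_\eta-w)/\eta\to\underline b$ pointwise as $\eta\to0$. By \eqref{below} and its analogue for $\overline z$,
\begin{equation}\label{sandwich}
\underline b(x'')\leq\underline z(x)\leq\overline z(x)\leq\overline b(x'').
\end{equation}

Second, let a smooth function $\varphi$ touch $\underline b$ from below at $x_0\neq0$. For small $\eta$, the tangent planes of $w+\eta\varphi$ at points near $x_0$ lie below $w+\eta\underline b$ in all of $F$. So $w+\eta\varphi$ touches $w_\eta$ from below at $x_0$, and \eqref{key} gives $\det D^2(w+\eta\varphi)\leq\det D^2w$ there. Letting $\eta\to0$, we see that $\underline b$ is a viscosity supersolution of
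\begin{equation}\label{lin}
w^{kl}\partial_{kl}b=0\quad\text{in }F\setminus\{0\},
\end{equation}
where $(w^{kl})=(D^2w)^{-1}$. Likewise $\overline b$ is a subsolution.

\emph{Step 4: $\underline b=\overline b$ almost everywhere.} Let $\nu$ be a weak limit of the restrictions of $\mu_j$ to $\Gamma^1_j\cap\Gamma^2_j$. By \eqref{super},
\[
\MA\tilde g^1+\MA\tilde g^2-\bar\mu\leq\nu\leq\bar\mu .
\]
A point $x_0$ of the support of $\nu$ is a limit of points $x_j\in\Gamma^1_j\cap\Gamma^2_j$. Both $g^1_j$ and $g^2_j$ have supporting planes at $x_j$, whose slopes are bounded by \eqref{env}. The functions $u^i_j$ are locally uniformly Lipschitz. Hence $|z_j(x)-z_j(x_j)|\leq C\eta^{-1}|x-x_j|$ near $x_0$, and so $\underline z(x_0)=\overline z(x_0)$. Consequently
\[
\bar\mu|_{\{\underline z<\overline z\}}\leq\bar\mu-\nu\leq2\bar\mu-\MA\tilde g^1-\MA\tilde g^2 .
\]
The left side does not depend on $\eta$. The right side tends weakly to zero as $\eta\to0$, because $|\tilde g^i-\bar u|\leq C_0\eta(1+\bar u)$. This proves the claim.

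\emph{Step 5: conclusion.} If $m=1$, then \eqref{key} says that $w_\eta-w$ is concave. So $\underline b$ is concave and $\overline b$ is convex, and by Step 4 they are the same affine function.

Let $m\geq2$. The nonnegative subsolution $\overline b-\underline b$ of \eqref{lin} vanishes almost everywhere, hence everywhere in $F\setminus\{0\}$. So $b=\underline b=\overline b$ is a smooth solution there. Its component along a spherical harmonic of degree $l$ solves an Euler equation, whose exponents $s$ are the roots of
\[
I(s):=\frac mNs(s-1)+(m-1)s=l(l+m-2).
\]
For $l\geq1$ one root is negative. The other equals $1$ if $l=1$. It exceeds $\gamma$ if $l\geq2$, since $I(\gamma)=m+N<2m$. For $l=0$ the roots are $0$ and $s_0=1-N(m-1)/m<1$. As $|b|\leq C_0(1+w)$, we obtain $b=\ell+\kappa|x''|^{s_0}$ with $\ell$ affine, and $\kappa=0$ unless $s_0>0$.

By semicontinuity, $\underline b(0)\leq\ell(0)$. If $\kappa>0$, or if $\kappa=0$ and $\underline b(0)<\ell(0)$, then
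\[
w+\eta\underline b\geq\eta\underline b(0)+\eta D\ell\cdot x''+c|x''|\quad\text{in }F,
\]
with equality at the origin. Then $\MA w_\eta$ has an atom, contrary to \eqref{key}. The same reasoning applies to $-\overline b$. So $\kappa=0$ and $\underline b=\overline b=\ell$ in all of $F$.

In both cases \eqref{sandwich} shows that $z_j$ converges locally uniformly to an affine function of $x''$. This contradicts \eqref{zj}.
\end{proof}

\subsection{The limit equation}
We use the following theorem on the compact $L_p$-Minkowski problem with $p=-N$. It is due to Andrews \cite{A} for $m=2$, and to Brendle--Choi--Daskalopoulos \cite{BCD} in general. \emph{If $0<N<m$, and $h>0$ is a smooth function on $\mathbb{S}^{m-1}$ with $\nabla^2h+hI>0$ and $h^{N+1}\det(\nabla^2h+hI)$ constant, then $h$ is constant.}

\begin{proposition}\label{liouville}
Let $U$ be a convex function on $\R^m$ with $\MA U=c_0|x|^{N-m}dx$ and $U\approx|x|^\gamma$ for large $|x|$. Then $U$ is the sum of a multiple of $|x|^\gamma$ and an affine function.
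\end{proposition}

\begin{proof}
For $m=1$ we integrate twice. Let $m\geq2$. We may assume that $c_0=1$ and that $U$ is normalised. The contact sets are compact, and by \cite{C1} one with more than one point could have only the origin as an extreme point. So $U$ is strictly convex, and it is smooth away from the origin.

The following computation is the monotonicity formula of \cite{CT} in our setting. The function $\phi=x\cdot DU$ increases from $0$ to $\infty$ along rays, with positive derivative. Let $J(t)=\MA U(\{\phi<t\})$, and let $d\sigma=|D\phi|^{-1}\det D^2U\,d\mathcal H^{m-1}$ on $\{\phi=t\}$, so that $J'=\int d\sigma$. The divergence theorem, applied in the variable $x$ and in the variable $y=DU$, gives
\[
\int(t+U_{kl}x_kx_l)\,d\sigma=NJ,\qquad\int(t+U^{kl}U_kU_l)\,d\sigma=mJ .
\]
With $Z=D^2U\,x-(\gamma-1)DU$, we deduce
\[
\int U^{kl}Z_kZ_l\,d\sigma=\gamma NJ-\gamma^2tJ' .
\]
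So $t^{-N/\gamma}J(t)$ is nonincreasing, and it is constant only if $U$ is homogeneous of degree $\gamma$.

Let $\hat U$ be a limit of $\lambda^{-\gamma}U(\lambda x)$ along a sequence $\lambda\to\infty$. It satisfies the same hypotheses, and the gradients converge away from the origin. Its monotone quantity is thus constant, equal to $\lim_{t\to\infty}t^{-N/\gamma}J(t)$. Hence $\hat U=h^\gamma/\gamma$, where $h$ is convex, homogeneous of degree one, and smooth and positive on $\mathbb{S}^{m-1}$. On the sphere the equation reads $(\gamma-1)h^{N+1}\det(\nabla^2h+hI)=1$. So $h$ is a constant, which the equation determines. Therefore $U$ is asymptotic to the radial solution, and Proposition \ref{unique} in dimension $m$ completes the proof.
\end{proof}

\begin{lemma}\label{model}
Let $u^j$ be normalised convex functions, with sections $S^j_t$ and $L^j_t$. Let $t_j\to\infty$ and $\MA(u^j)_{t_j}\to\bar\mu$. Suppose that $\dom(u^j)^*\subset(\overline L+\xi_j)\times F$ with $\xi_j\to0$, and that $|L^j_{t_j}|\to|L|$. Suppose also that, with a fixed $A$, the inclusions in \eqref{good} hold at $s=\lambda t_j$ for each $\lambda\geq1$ and all large $j$. Then $(u^j)_{t_j}\to\bar u$ locally uniformly.
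\end{lemma}

\begin{proof}
By \eqref{ball} and the inequality $u^j(x)\leq C|x'|+u^j(0,x'')$, the rescaled functions are locally bounded. Any limit has the form \eqref{split}, with $U$ normalised and $\MA U=\MA w$. By \eqref{good}, $U^*\approx|y''|^{1/\beta}$ at infinity, and so $U\approx|x''|^\gamma$ at infinity. Proposition \ref{liouville} gives $U=w$.
\end{proof}

\subsection{Blow-downs}
Let $u$ be a normalised solution of rank $m$. For large $t$, the section $S_t$ contains an $m$-dimensional disc of radius $cd(t)$. Since $|S_t|\to\infty$, Lemma \ref{grad} shows that $r(t)\to\infty$. Together with \eqref{ball} it gives
\begin{equation}\label{vol}
|S_t|\approx r(t)^N\quad\text{for large }t .
\end{equation}
Let $\lambda\geq1$. Projecting along a longest chord of $S_{\lambda t}$, we see that $d(\lambda t)/d(t)\leq C|S_{\lambda t}|/|S_t|$. Hence
\begin{equation}\label{growth}
c\lambda^{\frac1{N+1}}r(t)\leq r(\lambda t)\leq\lambda r(t).
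\end{equation}
By \eqref{ball}, the functions $u(r(t)x)/t$ are therefore bounded by $C(1+|x|^{N+1})$.

A \emph{blow-down} is a locally uniform limit $\hat u$ of these functions along a sequence $t_j\to\infty$ with $b_{m+1}(t_j)/d(t_j)\to0$. Here $b_{n+1}=0$. By the definition of the rank, blow-downs exist. They form a compact set, by a diagonal argument. The sections $\{\hat u^*\leq\lambda\}$ are the limits of $S_{\lambda t_j}/d(t_j)$; let $d_\lambda$ be the largest norm of a point in this set. Replacing $t_j$ by $\lambda t_j$ shows that $\lambda^{-1}\hat u^*(d_\lambda y)$ is again the Legendre transform of a blow-down, for every $\lambda>0$.

\begin{lemma}\label{weight}
In suitable orthonormal coordinates, a blow-down has the form $\hat u=U(x'')$. Let $V=U^*$, and let $\Omega\subset\R^m$ be the interior of $\dom V$. There is a positive function $\rho$ on $\Omega$, with $\rho^{1/n}$ concave, such that
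\begin{equation}\label{OT}
\int_{\partial U(B)}\rho\,dy''=\mu_0(B):=\int_B|x''|^{N-m}dx''
\end{equation}
for all Borel sets $B\subset\R^m$. Here $\rho=0$ outside $\Omega$. Moreover $\partial U(0)=\{0\}$.
\end{lemma}

\begin{proof}
Apply a convergent sequence of rotations, so that the $m$ longest axes of the John ellipsoid of $S_{t_j}$ span $F$. This does not affect \eqref{f}. The sections of $\hat u$ then lie in $F$, so $\hat u=U(x'')$. Each set $\{V\leq\lambda\}$ contains a ball of radius $cd_\lambda>0$.

Let $A_j$ be the linear map which multiplies $F$ by $d(t_j)$, and the $i$-th axis by $b_i(t_j)$ for $i>m$. Put $v_j(y)=v(A_jy)/t_j$. The sets $\{v_j\leq1\}$ are uniformly bounded and contain balls of a fixed radius. Along a subsequence, the epigraphs of $v_j$ converge to that of a convex function $\tilde v$, whose domain has nonempty interior $\tilde\Omega$. The sublevel sets converge, $\pi\{\tilde v\leq\lambda\}=\{V\leq\lambda\}$, and $Dv_j\to D\tilde v$ almost everywhere in $\tilde\Omega$.

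Put $\xi_j(y)=Dv(A_jy)/r(t_j)$. Then
\[
D_{y''}v_j=\xi_j'',\qquad|D_{y'}v_j|\leq\frac{b_{m+1}(t_j)}{d(t_j)}\,|\xi_j| .
\]
By Lemma \ref{grad}, the maps $\xi_j$ are bounded in measure on $\{v_j\leq\lambda\}$ for each $\lambda$. Hence $D_{y'}\tilde v=0$, so that $\tilde v=V(y'')$ in $\tilde\Omega$, and $\pi\tilde\Omega=\Omega$. Let $\rho(y'')$ be the volume of the fibre of $\tilde\Omega$ over $y''$, with $\rho=1$ if $m=n$. It is finite because sublevel sets are bounded. By the Brunn--Minkowski inequality, $\rho^{1/n}$ is concave.

The map $\xi_j$ pushes Lebesgue measure forward to $r(t_j)^nf(r(t_j)x)\,dx/\det A_j$, and $\det A_j\approx r(t_j)^N$ by \eqref{vol}. So along a subsequence, for all $\zeta\in C_c(\R^m)$,
\[
\int\zeta(\xi_j'')\,dy\to c\int\zeta\,d\mu_0 .
\]
On $\{v_j>\lambda\}$ we have $|\xi_j|\geq c\lambda^{1/(N+1)}$, by \eqref{ball} and \eqref{growth}. Since $\zeta(x'')|x|^{N-n}$ is integrable, this set contributes uniformly little when $\lambda$ is large. So the left side also converges to $\int_\Omega\zeta(DV)\rho\,dy''$. This is \eqref{OT}, after $\rho$ is multiplied by a constant.

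Finally, $\partial U(0)=\bigcap_{\lambda>0}\{V\leq\lambda\}$ has empty interior by \eqref{OT}. So $d_\lambda\to0$ as $\lambda\to0$, and $\partial U(0)=\{0\}$.
\end{proof}

The next lemma adapts the localisation argument of \cite{C1}; compare \cite{JS} for doubling densities.

\begin{lemma}\label{local}
If a contact set $\Sigma=\partial V(y)$ of a blow-down has more than one point, then $y=0$ and $\Sigma$ is a cone with vertex at the origin.
\end{lemma}

\begin{proof}
Since $\Omega\neq\emptyset$, the set $\Sigma$ contains no line. It suffices to show that $\Sigma$ has no exposed point $x_0\neq0$. Then the origin is its only extreme point, so $\Sigma$ is a cone, and $y\in\partial U(0)=\{0\}$.

Suppose that $x_0\in\Sigma\setminus\{0\}$ and that $\xi\cdot(x-x_0)<0$ on $\Sigma\setminus\{x_0\}$. Let $\ell$ be the affine function with slope $y$ supporting $U$. Fix $\eta>0$ so small that $\Sigma\cap\{\xi\cdot(x-x_0)\geq-\eta\}$ lies in $B_{|x_0|/4}(x_0)$ and contains a point where equality holds. As $\eps\downarrow0$, this set is the decreasing limit of
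\[
G=\{g\leq0\},\qquad g=\frac{U-\ell}{\eps\eta}-1-\frac{\xi\cdot(x-x_0)}\eta .
\]
So $\delta=\max_G\xi\cdot(x-x_0)\to0$. For small $\eps$ we have $g\geq-2$ and $g(x_0)=-1$, and the density of $\mu_0$ is comparable to a constant on $G$.

Make an affine change of variables so that $B_1\subset G\subset B_m$, and transform $\rho$ and $\mu_0$ so that \eqref{OT} holds for $g$. Then $\partial g(B_{1/2})\subset \overline B_4$, while $\partial g(G)$ contains $\Pi=(G-x_0)^\circ$. The convex set $\Pi$ contains $B_{1/(2m)}$ and a point of norm at least $\eta/(2m\delta)$. By the concavity of $\rho^{1/n}$, we have $\rho\geq2^{-n}\rho(0)>0$ on $\frac12\Pi$, and $\rho\leq C\rho(0)$ on $B_4$. Therefore
\[
c\rho(0)|\Pi|\leq\mu_0(G)\leq C\mu_0(B_{1/2})\leq C\rho(0).
\]
This is impossible, since $|\Pi|\to\infty$.
\end{proof}

\begin{lemma}\label{round}
For every blow-down, $\{V\leq1\}$ is the unit ball of $\R^m$.
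\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a cone.} We first prove that $\Omega=\R^m$. The tangent cone of $\overline\Omega$ at the origin is generated by $\{V\leq1\}$. Its solid angle is thus a lower semicontinuous function of the blow-down, and attains a minimum $\theta_0>0$.

By \eqref{OT}, each $\Omega$ is unbounded, so $d_\lambda\to\infty$. Any limit of $\lambda^{-1}V(d_\lambda y)$ as $\lambda\to\infty$ has its domain in the recession cone of $\overline\Omega$. Hence this recession cone has solid angle at least $\theta_0$. For a minimising blow-down, the recession cone and the tangent cone coincide, so $\overline\Omega$ is a cone $\mathcal C$. It is enough to show that $\mathcal C=\R^m$.

\emph{Step 2: reflection.} Suppose $\mathcal C\neq\R^m$, and let $\mathcal C^\circ$ be the polar cone. There is a unit vector $e\in\mathcal C^\circ$ with $-e$ in the interior of $\mathcal C$. Otherwise, a nonzero vector separating this interior from $-\mathcal C^\circ$ would lie in $\mathcal C^\circ\cap\mathcal C=\{0\}$. With this choice, $U$ is nonincreasing in the direction $e$, and $x\cdot e>0$ on $\mathcal C^\circ\setminus\{0\}$. Since a positive concave function on a ray is nondecreasing,
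\begin{equation}\label{mono}
\rho(y-se)\geq\rho(y)\quad\text{for }y\in\R^m,\ s\geq0 .
\end{equation}

Suppose that $y\in\partial U(x)$ and $y\cdot e=0$. Then $\partial V(y)$ contains the ray $x+\R_+e$. By Lemma \ref{local}, $U$ vanishes on the ray $\R_+x$, so $x\in\mathcal C^\circ$. By compactness, there is thus $\kappa>0$ such that $y\cdot e\leq-4\kappa$ whenever $y\in\partial U(x)$, $x\cdot e\leq0$ and $\frac12\leq|x|\leq1$.

Let $\sigma$ be the reflection in $e^\perp$, let $B^+=B_1\cap\{x\cdot e>0\}$, and put $W=U+\kappa\,x\cdot e$. For $|x|=1$ and $x\cdot e\geq0$, integrating over the last quarter of the segment from $x$ to $\sigma x$ gives $U(\sigma x)-U(x)\geq2\kappa\,x\cdot e$. So $W\leq W\circ\sigma$ on $\partial B^+$. We claim that the same holds in $B^+$.

If not, $W-W\circ\sigma>2\tau$ somewhere in $B^+$, for some $\tau>0$. Put $\tilde\sigma x=\sigma x-\eta e$, with $\eta>0$ so small that $|W\circ\tilde\sigma-W\circ\sigma|<\tau$ on $\overline B_1$. The open set
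\[
G=\{x\in B^+:W(x)>W(\tilde\sigma x)+\tau\}
\]
is nonempty and compactly contained in $B^+$. By Aleksandrov's lemma \cite[Lemma 1.4.1]{G}, $\sigma\,\partial W(G)\subset\partial W(\tilde\sigma G)$. Since $W>W\circ\sigma$ in $G$, every $y\in\partial W(G)$ has $y\cdot e>0$. With $\tilde\rho(y)=\rho(y-\kappa e)$, we obtain from \eqref{OT} and \eqref{mono} that
\[
\mu_0(G)=\int_{\partial W(G)}\tilde\rho\leq\int_{\sigma\partial W(G)}\tilde\rho\leq\mu_0(\tilde\sigma G).
\]
But $|\tilde\sigma x|>|x|$ on $G$ and $N<m$, so $\mu_0(\tilde\sigma G)<\mu_0(G)$. This proves the claim.

The claim gives $U(-se)\geq2\kappa s$ for $0<s<1$, contrary to $\partial U(0)=\{0\}$. Hence $\Omega=\R^m$ for every blow-down.

\emph{Step 3: identification.} A positive concave function on $\R^m$ is constant, so $\MA U=c\mu_0$. The origin is interior to $\{V\leq1\}$. By compactness and scale invariance of the set of blow-downs,
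\[
B_{cd_\lambda}\subset\{V\leq\lambda\}\subset\overline B_{d_\lambda}\quad\text{for all }\lambda>0 .
\]
In particular $|DV|\leq C\lambda/d_\lambda$ on $B_{cd_\lambda/2}$. Together with \eqref{ball}, this yields $d_\lambda^m\approx(\lambda/d_\lambda)^N$, that is, $d_\lambda\approx\lambda^\beta$. So $U\approx|x|^\gamma$. By Proposition \ref{liouville} and the normalisation, $U$ is radial. Since $d_1=1$, the lemma follows.
\end{proof}

\subsection{The asymptotic cylinder}

\begin{proposition}\label{cyl}
The domain of a normalised solution $u$ of rank $m$ is an $m$-cylinder $L\times\R^m$, and $u/\bar u\to1$ at infinity.
\end{proposition}

\begin{proof}
Let $F_t$ be the linear span of the $m$ longest axes of the John ellipsoid of $S_t$. Then $S_t$ lies within distance $2nb_{m+1}(t)$ of $F_t$. Lemma \ref{round} and compactness give the following statement.

\smallskip
$(*)$ \emph{If $t$ is large and $b_{m+1}(t)/d(t)$ is small, then $S_t/d(t)$ is within Hausdorff distance $\frac1{100}$ of the unit ball of $F_t$.}
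\smallskip

If $m=n$, this shows that $\Omega^*=\R^n$. Let $m<n$. Choose $t_0$ large with $\eps=b_{m+1}(t_0)/d(t_0)$ small, and take $F=F_{t_0}$, $E=F^\perp$. Write $t_i=2^it_0$ and $d_i=d(t_i)$. Note that $\diam L_{t_0}\leq C\eps d_0$. We prove by induction that
\begin{equation}\label{ind}
\pi S_{t_i}\supset B''_{d_i/2},\qquad L_{t_i}\text{ is contained in a translate of }2L_{t_0}.
\end{equation}
For $i=0$ this follows from $(*)$. The constants below do not depend on $t_0$, $\eps$ or $i$.

Assume \eqref{ind} for all indices $l\leq i$. By the first inclusion and convexity, every fibre of $S_{t_l}$ parallel to $E$ lies in a translate of $3L_{t_l}$. So $|S_{t_l}|\approx|L_{t_0}|d_l^m$, and \eqref{vol} gives $d_l\geq c2^{l\beta}d_0$. Hence Lemma \ref{fibre} applies at level $t_l$, with $C\eps2^{-l\beta}$ in place of $\eps$. For small $\eps$ the product of the resulting factors is at most $2$. This is the second assertion for $i+1$.

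The fibres of $S_{t_{i+1}}\subset2S_{t_i}$ have diameter at most $C\eps d_0$. Every subspace of dimension $m+1$ meets $E$ nontrivially, so $b_{m+1}(t_{i+1})\leq C\eps d_0$. Thus $(*)$ applies at $t_{i+1}$. Moreover, $S_{t_0}\subset S_{t_{i+1}}$ lies within $C\eps d_0$ of $F_{t_{i+1}}$. By $(*)$ at $t_0$, each unit vector of $F$ is within $\frac1{50}$ of $F_{t_{i+1}}$. The first assertion for $i+1$ follows.

By \eqref{ind}, $\Omega^*\cap E$ is bounded and $\pi\Omega^*=F$. The recession cone of $\overline{\Omega^*}$ therefore meets $E$ only at the origin and projects onto $F$. Such a convex cone is a linear subspace of dimension $m$. So $\Omega^*$ is an $m$-cylinder.

Now choose the splitting so that $\Omega^*=L\times F$. Then $b_{m+1}$ is bounded, $(*)$ holds for all large $t$, and $|L_t|\to|L|$. Thus $|S_t|\approx d(t)^m$, and $d(t)\approx t^\beta$ by \eqref{vol}. Lemma \ref{model} gives $u_t\to\bar u$ locally uniformly, which means that $u/\bar u\to1$.
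\end{proof}

\subsection{Existence}

\begin{proposition}\label{exist}
Every $m$-cylinder $L\times F$ is the domain of a solution of rank $m$.
\end{proposition}

\begin{proof}
For large $T$, let $R$ be the radius of the ball $Dw^*(\{w^*\leq T\})$. The restriction of $\mu$ to $\{|x''|<R\}$ is finite, since $N<m$. Choose a ball $B''$ centred at the origin such that $|L\times B''|$ equals its mass. By McCann's theorem \cite{Mc}, there is a convex function $v$ on the interior of $L\times B''$, unique up to a constant, whose gradient pushes Lebesgue measure forward to this restriction. Its Legendre transform $u^T$ is finite on $\R^n$, and $\MA u^T=\mu|_{\{|x''|<R\}}$. We take $u^T(0)=0$.

The rescaled functions $(u^T)_T$ are uniformly Lipschitz. A limit as $T\to\infty$ has its subgradients in $\overline L\times\{w^*\leq1\}$. Its Monge--Amp\`ere measure is the restriction of $\bar\mu$ to $Dw^*(\{w^*\leq1\})$, whose mass is the volume of that cylinder. By uniqueness in McCann's theorem, its Legendre transform equals $w^*(y'')$ on the cylinder. In particular, the minimum points of $v$ satisfy $|y''|=o(T^\beta)$.

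Translate a minimum point to the origin, so that $u^T$ is normalised. Along a sequence $T\to\infty$ the corresponding translates of $L$ converge, and we rename the limit $L$. Fix $A$ so large that the sections of $\bar u$ satisfy \eqref{good} with $A/2$ in place of $A$. Let $t_T$ be the infimum of all $t\geq1$ such that $u^T$ satisfies \eqref{good} for every $s\in[t,T]$. The convergence just proved shows that $t_T/T\to0$ and $|L_T|\to|L|$. By Lemma \ref{iter},
\begin{equation}\label{full}
|L_t|\geq(1-Ct^{-c})|L_T|\quad\text{for }t_T<t\leq T .
\end{equation}

Suppose $t_T\to\infty$ along a subsequence. Then Lemma \ref{model} applies at the levels $2t_T$, and $(u^T)_{2t_T}\to\bar u$. So \eqref{good} holds also for $s\in[t_T/2,2t_T]$ when $T$ is large, contrary to the definition of $t_T$.

Hence $t_T$ is bounded. By \eqref{ball} and \eqref{good}, a subsequence of $u^T$ converges locally uniformly to a solution of \eqref{MA}. By \eqref{good} and \eqref{full}, its domain is $L\times F$ and its rank is $m$. It remains to translate back.
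\end{proof}

\begin{proof}[Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}]
Propositions \ref{cyl} and \ref{exist} give the shape of the domain, the asymptotic formula and existence in Theorem \ref{T3}. The formula is preserved when $M$ and $L$ are translated together. Let two solutions of rank $m$ have the same domain $L\times F$. We may assume $0\in L$, and then Proposition \ref{unique} shows that they differ by a translation. This proves Theorem \ref{T3}.

If $N<1$, every solution has rank $m>N$, and Theorem \ref{T1} follows. By Lemma \ref{onto}, it applies to all translators with $\frac13<\alpha<\frac12$. Translate such a translator so that $v$ has its minimum on $\{y''=0\}$. For $O\in O(m)$, the function $v(y',Oy'')$ defines a translator with the same domain and the same lowest point. By uniqueness it equals $v$. This proves Theorem \ref{T2}.
\end{proof}

\section{The case of $q\geq3$}

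In this section we prove Theorem \ref{T4}. Thus $f=(1+|x|^2)^{(N-n)/2}$ with $1\leq N<n$, and we write $x=(x',x_n)$. The construction follows the scheme of \cite{CW96,JW}. The main point is that the resulting translator is entire.

\subsection{Existence}

\begin{lemma}\label{nonrad}
Equation \eqref{MA} has a normalised solution $u$, depending only on $|x'|$ and $|x_n|$, such that $u(e_n)=2u(e_1)$ and $u(x)\geq u(|x|e_1)$ for all $x$.
\end{lemma}

\begin{proof}
For $R>2$ and $1\leq\lambda\leq R$, solve $\det D^2u=f$ in the ellipsoid $\{|x'|^2/R^2+x_n^2/\lambda^2<1\}$ with constant boundary values \cite{CNS}, and take $u(0)=0$. The solution depends only on $|x'|$ and $|x_n|$, and it is continuous in $\lambda$.

Since $f$ is radial, $\psi=x_1u_n-x_nu_1$ satisfies $u^{kl}\psi_{kl}=0$. It is nonnegative on the boundary of the part of the ellipsoid where $x_1,x_n>0$, hence also inside. Thus $u$ is nondecreasing along circular arcs running from the $x_1$-axis towards the $x_n$-axis.

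The ratio $u(e_n)/u(e_1)$ equals $1$ for $\lambda=R$. For $\lambda=1$ it is at least $R$, by convexity. Choose $\lambda$ so that it equals $2$. Then $\{u\leq u(e_1)\}$ lies between $B_{1/2}$ and $\overline B_1$. So $u(e_1)\approx1$, and the boundary value is at least $cR$.

For $t$ below the boundary value, $G_t=\{u\leq t\}$ is symmetric about the origin. Since $f$ decreases along rays,
\[
|G_t|\,\mu(G_t)\leq2^n|G_t|\,\mu(\tfrac12G_t)\leq Ct^n .
\]
The Aleksandrov maximum principle now gives $G_{t/2}\subset(1-c)G_t$. Hence the ellipsoids exhaust $\R^n$ as $R\to\infty$, and the solutions are locally uniformly bounded. Any limit has the required properties.
\end{proof}

\subsection{The domain}

\begin{lemma}
The translator given by Lemma \ref{nonrad} is entire.
\end{lemma}

\begin{proof}
Let $g(R)=u(Re_1)$. If $g(R)/R\to\infty$, then $u$ is superlinear and $\Omega^*=\R^n$. Suppose instead that $g'\leq C$. Then $|D_{x'}u|\leq C$ in $\R^n$, and $t(R)=Rg'(R)-g(R)+2$ satisfies
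\begin{equation}\label{sum}
\int_1^\infty t(R)R^{-2}\,dR<\infty .
\end{equation}
Fix a large $R$. Put $t=t(R)$ and $b=g'(R)$, and define $s>0$ by $u(se_n)=t$. Since $u\geq c|x|-C$, we have $s\leq Ct\leq CR$.

We have $u(x)\geq g(|x'|)\geq b|x'|-t$ everywhere. For $|x'|\leq R/2$ and $|x_n|\leq s/2$ we also have
\[
u(x)\leq\tfrac12g(2|x'|)+\tfrac12u(2x_ne_n)\leq b|x'|+t .
\]
So on $Q=\{R/8\leq|x'|\leq R/4,\ |x_n|\leq s/4\}$, convexity gives $\big||D_{x'}u|-b\big|\leq Ct/R$ and $|u_n|\leq Ct/s$. Therefore
\[
c\,sR^{N-1}\leq\mu(Q)=|Du(Q)|\leq\frac{Ct^2}{Rs}.
\]

On the other hand, $\{u\leq t\}$ lies in $Q'=\{|x'|\leq Ct,\ |x_n|\leq s\}$. Since $N\geq1$, the Aleksandrov maximum principle gives
\[
t^n\leq C|Q'|\,\mu(Q')\leq C\,t^{n-1}s\cdot s\,t^{N-1}\log t .
\]
Combining the two estimates, we get $s^2R^N\leq Ct^2\leq Cs^2t^N\log t$. Hence $t(R)\geq cR/\log R$, which contradicts \eqref{sum}.
\end{proof}

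An axis of rotational symmetry would pass through the lowest point of the translator, and then $u$ would be radial. Since $u(e_n)=2u(e_1)$, this is not the case, and Theorem \ref{T4} is proved.

\begin{thebibliography}{99}

\bibitem{A} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. 16 (2003), 443--459.

\bibitem{BCD} S. Brendle, K. Choi and P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017), 1--16.

\bibitem{C1} L. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990), 129--134.

\bibitem{C2} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.

\bibitem{CL} L. Caffarelli and Y. Y. Li, \emph{An extension to a theorem of J\"orgens, Calabi, and Pogorelov}, Comm. Pure Appl. Math. 56 (2003), 549--583.

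\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations I}, Comm. Pure Appl. Math. 37 (1984), 369--402.

\bibitem{CCK} B. Choi, K. Choi and S. Kim, \emph{Translating surfaces under flows by sub-affine-critical powers of Gauss curvature}, arXiv:2104.13186.

\bibitem{CDL} K. Choi, P. Daskalopoulos and K.-A. Lee, \emph{Translating solutions to the Gauss curvature flow with flat sides}, Anal. PDE 14 (2021), 595--616.

\bibitem{CW95} K.-S. Chou and X.-J. Wang, \emph{Minkowski problems for complete noncompact convex hypersurfaces}, Topol. Methods Nonlinear Anal. 6 (1995), 151--162.

\bibitem{CW96} K.-S. Chou and X.-J. Wang, \emph{Entire solutions of the Monge--Amp\`ere equation}, Comm. Pure Appl. Math. 49 (1996), 529--539.

\bibitem{CT} T. C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, arXiv:2507.05395.

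\bibitem{G} C. E. Guti\'errez, \emph{The Monge--Amp\`ere equation}, Birkh\"auser, 2001.

\bibitem{HL} Y. Huang and J. Liu, \emph{Noncompact $L_p$-Minkowski problems}, Indiana Univ. Math. J. 70 (2021); arXiv:1812.03309.

\bibitem{JS} Y. Jhaveri and O. Savin, \emph{On the regularity of optimal transports between degenerate densities}, Arch. Ration. Mech. Anal. 245 (2022), 819--861.

\bibitem{JW} H. Jian and X.-J. Wang, \emph{Existence of entire solutions to the Monge--Amp\`ere equation}, Amer. J. Math. 136 (2014), 1093--1106.

\bibitem{Mc} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995), 309--323.

\bibitem{P} A. V. Pogorelov, \emph{An analogue of the Minkowski problem for infinite complete convex hypersurfaces}, Dokl. Akad. Nauk SSSR 250 (1980), 553--556.

\bibitem{R} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

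\bibitem{S} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{U88} J. Urbas, \emph{Global H\"older estimates for equations of Monge--Amp\`ere type}, Invent. Math. 91 (1988), 1--29.

\bibitem{U98} J. Urbas, \emph{Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers}, Math. Ann. 311 (1998), 251--274.

\bibitem{W} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011), 1185--1239.

\end{thebibliography}

\end{document}
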